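\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\re}{\operatorname{Re}}
\renewcommand{\emptyset}{\varnothing}
\newenvironment{pf}[1][Proof]{\par\medskip\noindent{\bf #1:}\ }
{\hfill$\blacksquare$\par\medskip}

\begin{document}
\title{Cut-and-paste of words and the lattice of \\
linear cycles on a Fermat variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Degtyarev and Shimada: on a complex Fermat
variety of any degree $m$ and any even dimension $n$, the standard linear
subspaces of dimension $n/2$ generate a primitive subgroup of the middle
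cohomology. The integral Hodge conjecture follows when $m$ is prime, when
$m=4$ and when every prime factor of $m$ exceeds $n+2$. The proof is a
recursion on sets of words which produces a triangular basis with all
pivots equal to $1$.
\end{abstract}

\section{Introduction}

Throughout the paper, $m\ge3$ is an integer.\footnote{2020
{\em Mathematics Subject Classification}. Primary 14C30, 14J70;
Secondary 05E40, 13P10. {\em Keywords and phrases.} Fermat variety,
linear cycle, integral Hodge conjecture, dominance order.}
For even $n\ge2$ and $N=n+2$, the \textit{Fermat variety} of dimension $n$ is
\[ X=\{z_1^m+\cdots+z_N^m=0\}\subset\PP^{N-1}(\CC). \]
Split the $N$ indices into pairs and, for each pair $\{i,j\}$, impose an
equation $z_i=\xi_{ij}z_j$ with $\xi_{ij}^m=-1$. The solutions form a
\textit{standard subspace}, a linear space of dimension $n/2$ inside $X$.
Let $L(X)\subseteq H^n(X;\ZZ)$ be the group generated by the classes of
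standard subspaces. A subgroup is \textit{primitive} if the quotient by it
has no torsion. For $n=2$ and $m=3$, for instance, the standard subspaces
are the $27$ lines and $L(X)=H^2(X;\ZZ)$.

Aoki and Shioda \cite{AS} asked whether lines generate the N\'eron--Severi
group of a Fermat surface over $\ZZ$ whenever they do so over $\QQ$. This
was verified for $m\le100$ in \cite{SSL} and settled by Degtyarev \cite{D}.

\begin{theo}
\label{theo:D}
If $n=2$ then $L(X)$ is primitive in $H^2(X;\ZZ)$.
\end{theo}

Degtyarev and Shimada \cite{DS} conjectured the same in every even
dimension. They proved analogous statements for certain subfamilies of the
standard subspaces, and checked the conjecture by computer for some small
values of $m$ with $n\le8$. Aljovin, Movasati and Villaflor \cite{AMV},
also by computer, obtained the integral Hodge conjecture for the quartic
and quintic Fermat fourfolds. For $n\ge4$, these computations are the best
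earlier results known to us. We prove the conjecture in full, without using
Theorem \ref{theo:D}.

\begin{theo}
\label{theo:main}
For every $m\ge3$ and every even $n\ge2$, the subgroup $L(X)$ is primitive
in $H^n(X;\ZZ)$.
\end{theo}

As a consequence, the integral Hodge conjecture holds for all
even-dimensional Fermat varieties of prime degree, and for many others
(Corollary \ref{coro:hodge}).

Behind Theorem \ref{theo:main} is a statement about integer matrices. Set
\[ r=m-1,\qquad \varphi(t)=1+t+\cdots+t^r,\qquad
V=\ZZ[t^{\pm1}]/(\varphi),\qquad R_N=V^{\otimes N}. \]
The ring $R_N$ has variables $t_1,\ldots,t_N$. The monomials
$t_1^{a_1}\cdots t_N^{a_N}$, $0\le a_i<r$, form a basis, which we order
lexicographically by $(a_N,\ldots,a_1)$. A family of elements of $R_N$ is
\textit{triangular} if their lowest monomials are distinct and have
coefficient $1$. A \textit{diagonal} in the variables $x,y$ is an element of
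\[ D=\{g\in V\otimes V : (xy-1)g=0\}. \]
For even $N$, let $I_N\subseteq R_N$ be the ideal spanned by the products
of $N/2$ diagonals in disjoint pairs of variables.

\begin{theo}
\label{theo:basis}
For every even $N$, the group $I_N$ has a triangular basis. In particular,
$R_N/I_N$ is a free abelian group.
\end{theo}

When $m=4$ and $N=2$, such a basis is given by the rows of
\[ \begin{pmatrix}
1&0&0&1&1&0&1&1&1\\
0&1&0&0&1&1&-1&0&0\\
0&0&1&-1&-1&0&0&-1&0
\end{pmatrix}, \]
with columns indexed by $1,x,x^2,y,xy,\ldots,x^2y^2$. For larger $N$ the
generators coming from different pairings satisfy many relations, and the
difficulty is to eliminate them without ever dividing.

Our use of unit pivots follows the \textit{cut-and-paste} of Saldanha and Tomei \cite{ST},
who showed that the adjacency matrix of a quadriculated disk has free
cokernel. They work in a class of regions large enough to be closed under
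cutting along a diagonal. Each cut corresponds to an elimination with unit
pivots, and what is left is, up to units, the matrix of a smaller region.
Our recursion has a similar form, though no theorem of \cite{ST} is needed. Our regions
are sets of words of length $N$. A region is cut into its lines in the last
direction, and the pieces are pasted into $r$ regions of words of length
$N-1$ (Proposition \ref{prop:cut}). Each region has an ideal, and
eliminating $t_N$ yields the ideals of the smaller regions
(Lemma \ref{lemma:step}).

In Section \ref{sect:diag} we relate standard subspaces to diagonals.
Regions are introduced in Section \ref{sect:geom}. Section
\ref{sect:blocks} contains three identities required only for even $m$.
Theorems \ref{theo:main} and \ref{theo:basis} are proved in Section
\ref{sect:alg}, and Section \ref{sect:hodge} deals with Hodge classes.

Several ingredients have precedents. The translation into commutative
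algebra is, in a slightly different form, that of \cite{DS}, and rests on
work of Pham \cite{P}. Slicing a finite set according to the sizes of its
fibers is a standard way to find lexicographic initial ideals \cite{CM}.
Recursions over partitions of this kind appear in \cite{GP} and, for
products of Vandermonde determinants and the dominance order, in
\cite{MOY}. The Pfaffians of Section \ref{sect:blocks} were suggested by
the invariant theory of the odd orthogonal group together with Kostant's
description of covariants \cite{K}.

\section{Diagonals}
\label{sect:diag}

The \textit{letters} are the $r$ complex roots of $\varphi$; they form the
alphabet $\cA$. Evaluation identifies $R_N\otimes\CC$ with the space of
functions on the set $\cA^N$ of \textit{words}, so identities in $R_N$ may
be checked word by word. A diagonal is an element of $R_2$ which vanishes
unless $xy=1$. The basic example is
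\[ \rho(x,y)=\frac{\varphi(x)-\varphi(y^{-1})}{x-y^{-1}}
=\sum_{a,b\ge0,\ a+b<r}x^ay^{-b}. \]
For a set $C$ of variables, $\Delta(C)$ denotes its Vandermonde
determinant, defined up to sign; it equals $1$ if $|C|\le1$.

\begin{lemma}
\label{lemma:remove}
Let $|C|=j$, $1\le j\le r$, and $y\notin C$. A suitable signed sum
\[ \sum_{x\in C}\pm\,\Delta(C\smallsetminus x)\,\rho(x,y) \]
involves only the powers $y^{j-r},\ldots,y^0$, and its coefficient of
$y^{j-r}$ is $\Delta(C)$.
\end{lemma}

\begin{pf}
Take the determinant with rows $(1,x,\ldots,x^{j-2},\rho(x,y))$, $x\in C$,
expanded along the last column. The coefficient of $y^{-b}$ in $\rho$ is
$1+x+\cdots+x^{r-1-b}$. It contributes $0$ for $b>r-j$ and $\Delta(C)$ for
$b=r-j$.
\end{pf}

\begin{prop}
\label{prop:top}
The group $H^n(X;\ZZ)/L(X)$ embeds in $R_N/I_N$.
\end{prop}

\begin{pf}
All cohomology is integral. On $\CC^p$ let $f=z_1^m+\cdots+z_p^m$,
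$Z_p=\{f=0\}$ and $U_p=\{\re f>0\}$. The set $U_1$ consists of $m$ open
sectors. Hence $H^*(\CC,U_1)$ is $V$, placed in degree $1$, with $t$ acting
as the rotation by $2\pi/m$.

Let $U'_p\supseteq U_p$ be the set of points with some coordinate in $U_1$.
The homotopy $u\mapsto(1-\theta)u+\theta\max(\re u,0)$ lifts through
$u=z^m$ to a homotopy of $\CC$ which starts at the identity and never
decreases $\re z^m$. Applied to all coordinates, it retracts both $U_p$ and
$U'_p$ onto the set of $z\ne0$ with every $z_i^m$ real and nonnegative. By
the K\"unneth formula, $H^*(\CC^p,U_p)$ is $R_p$, placed in degree $p$.

Let $p\ge2$. The map $f:\CC^p\smallsetminus Z_p\to\CC^*$ is a fiber bundle,
$U_p$ is homotopy equivalent to its fiber, and the monodromy acts as
$t_1\cdots t_p$. By the Wang sequence, the restriction
\[ H^{BM}_p(Z_p)=H^p(\CC^p,\CC^p\smallsetminus Z_p)\longrightarrow
H^p(\CC^p,U_p)=R_p \]
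has image $\ker(t_1\cdots t_p-1)$, and is injective for $p\ge3$. Here
$H^{BM}$ is Borel--Moore homology. Since $Z_2$ is a union of $m$ lines, the
classes of these lines generate $D$ as a group.

Now take $p=N$ and let $\eta$ be the hyperplane class of $X$. The smooth
variety $Z_N\smallsetminus0$ is a $\CC^*$-bundle over $X$. By the Lefschetz
theorem, $H^{n-1}(X)=0$ and $H^{n-2}(X)=\ZZ\eta^{n/2-1}$. The Gysin
sequence gives
\[ H^n(X)/\ZZ\eta^{n/2}\cong H^n(Z_N\smallsetminus0)\cong
H^{BM}_N(Z_N)\hookrightarrow R_N. \]
A standard subspace is sent to the class of its cone, which is a product of
$N/2$ lines, one in each coordinate plane of the pairing. The set of points
whose projection to one of these planes lies in $U_2$ misses the cone,
contains $U_N$ and is contained in $U'_N$. By naturality of the cross
product, the class of the cone in $R_N$ is thus, up to sign, the product of
the classes of the lines. So the image of $L(X)$ is exactly $I_N$.

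Finally, $\eta^{n/2}\in L(X)$: if one equation of a standard subspace is
dropped, the other $n/2$ cut $X$ along $m$ standard subspaces.
\end{pf}

\section{Geometric cut-and-paste}
\label{sect:geom}

In the recursion, $N$ is any nonnegative integer. The letters other than
$-1$ form $h=\lfloor r/2\rfloor$ pairs $\{\zeta,\zeta^{-1}\}$. Given a
word, take for each pair the absolute difference between the numbers of
occurrences of $\zeta$ and $\zeta^{-1}$. These $h$ numbers, sorted in
decreasing order, form the \textit{shape} of the word.

Let $\cP_N$ be the set of partitions $\nu=(\nu_1\ge\cdots\ge\nu_h\ge0)$,
subject when $m$ is odd to the condition $|\nu|\equiv N\pmod2$. It contains
the shapes of all words of length $N$. Put $\nu_{h+1}=0$ and
$S_q(\nu)=\nu_1+\cdots+\nu_q$, and write $\nu\le\mu$ if
$S_q(\nu)\le S_q(\mu)$ for all $q$. A subset $\Lambda\subseteq\cP_N$ is a
\textit{down-set} if $\nu\le\mu\in\Lambda$ and $\nu\in\cP_N$ imply
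$\nu\in\Lambda$. Its \textit{region} $W_N(\Lambda)\subseteq\cA^N$ consists
of the words with shape in $\Lambda$.

Let $\nu\in\cP_{N-1}$ have $\ell$ nonzero parts. Its \textit{extensions}
$\nu^{(1)},\ldots,\nu^{(r)}\in\cP_N$ are obtained by sorting each vector in
the list
\[ \nu-e_1,\ \ldots,\ \nu-e_\ell,\quad[\nu],\quad
\underbrace{\nu+e_{\ell+1},\ \ldots,\ \nu+e_{\ell+1}}_{2h-2\ell},\quad
\nu+e_\ell,\ \ldots,\ \nu+e_1. \]
The $e_i$ are the coordinate vectors, and the bracketed entry is present
only for even $m$. If a word has shape $\nu$, these are the shapes of the
$r$ words obtained by appending a letter; the bracketed one comes from the
letter $-1$.

\begin{lemma}
\label{lemma:mono}
We have $\nu^{(1)}\le\cdots\le\nu^{(r)}$. If $\nu\le\mu$ in $\cP_{N-1}$
then $\nu^{(j)}\le\mu^{(j)}$ for all $j$.
\end{lemma}

\begin{pf}
Fix $q$ with $1\le q\le h$ and set
\[ \alpha(\nu)=\#\{i:\nu_i>\nu_{q+1}\},\qquad
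\beta(\nu)=\begin{cases}\#\{i:\nu_i\ge\nu_q\},&\nu_q>0,\\
2h-\ell,&\nu_q=0.\end{cases} \]
Notice that $\alpha\le q\le\beta$ always. Lowering a part $\nu_i$ changes
$S_q$ exactly when $\nu_i>\nu_{q+1}$, and raising it changes $S_q$ exactly
when $\nu_i\ge\nu_q$. Thus $S_q(\nu^{(j)})-S_q(\nu)$ equals $-1$ for
$j\le\alpha(\nu)$, equals $1$ for $j>r-\beta(\nu)$, and vanishes otherwise.
This proves the first claim. For the second, there is nothing to do if
$S_q(\mu)\ge S_q(\nu)+2$.

Suppose $S_q(\mu)=S_q(\nu)$. We need $\alpha(\mu)\le\alpha(\nu)$ and
$\beta(\mu)\ge\beta(\nu)$. Comparison of $S_{q-1}$ and $S_{q+1}$ gives
$\nu_q\ge\mu_q\ge\mu_{q+1}\ge\nu_{q+1}$. If $\nu_q>\nu_{q+1}$ then
$\alpha(\nu)=\beta(\nu)=q$, which suffices. Otherwise these four parts have
a common value $c$. For $a=\alpha(\nu)$, the inequality
$S_a(\mu)\ge S_a(\nu)$ gives $\mu_{a+1}+\cdots+\mu_q\le(q-a)c$, so
$\mu_{a+1}=c$ and $\alpha(\mu)\le a$. If $c=0$ then $\beta=2h-\alpha$ for
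both partitions. If $c>0$ and $b=\beta(\nu)$, then
$\mu_{q+1}+\cdots+\mu_b\ge(b-q)c$, so $\mu_b=c$ and $\beta(\mu)\ge b$.

Suppose $S_q(\mu)=S_q(\nu)+1$. We need $\alpha(\mu)+\beta(\nu)\le r$. If
$\nu_q>0$, both terms are at most $h$. If $\nu_q=0$, then $\ell<q$ and
$\mu_{\ell+1}+\cdots+\mu_q\le1$. Hence $\alpha(\mu)\le\ell+1$ and
$\alpha(\mu)+\beta(\nu)\le2h+1$. Equality forces
$\mu_{\ell+1}=1>\mu_{q+1}$ and so $|\mu|=|\nu|+1$. By the definition of
$\cP_{N-1}$ this happens only for even $m$, and then $r=2h+1$.
\end{pf}

\textit{Cut-and-paste} replaces a down-set $\Lambda\subseteq\cP_N$,
$N\ge1$, by the sets
\[ \Lambda_j=\{\nu\in\cP_{N-1}:\nu^{(j)}\in\Lambda\},\qquad
j=1,\ldots,r. \]

\begin{prop}
\label{prop:cut}
Each $\Lambda_j$ is a down-set, and
$|W_N(\Lambda)|=\sum_{j=1}^r|W_{N-1}(\Lambda_j)|$.
\end{prop}

\begin{pf}
The first claim follows from Lemma \ref{lemma:mono}. A word of length $N-1$
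and shape $\nu$ has as many continuations in $W_N(\Lambda)$ as there are
indices $j$ with $\nu\in\Lambda_j$.
\end{pf}

For example, take $m=5$, $N=3$ and $\Lambda=\{(1)\}$. Then
$\Lambda_1=\{\emptyset,(1,1),(2)\}$, $\Lambda_2=\{\emptyset,(1,1)\}$ and
$\Lambda_3=\Lambda_4=\{\emptyset\}$. The count reads $36=16+12+4+4$.

\section{Blocks}
\label{sect:blocks}

In this section $m$ is even, so that $r=2h+1$ and the letter $-1$ is its
own inverse. Write $Y(t)=t+2+t^{-1}$ and
\[ \chi(t)=\frac{t^{-h}\varphi(t)}{1+t}
=\sum_{|k|\le h}p_{|k|}t^k=P(Y(t)). \]
Here $p_h=1$ and $P$ is a monic integer polynomial. Its roots are the $h$
distinct nonzero numbers $Y(\zeta)$, $\zeta\in\cA\smallsetminus\{-1\}$,
while $Y(-1)=0$. In $V$ we have $t\chi=-\chi$.

We identify $f_1\wedge\cdots\wedge f_p\in\bigwedge^pV$ with
$\det(f_i(x_j))\in R_p$. Let $P[Y,Y']$ be the polynomial
$(P(Y)-P(Y'))/(Y-Y')$, and define
\[ \omega(x,y)=(x-y)\,P[Y(x),Y(y)]
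=\frac{\chi(x)-\chi(y)}{1-(xy)^{-1}}. \]
From $x^k+x^{-k}-y^k-y^{-k}=(x^k-y^k)(1-(xy)^{-k})$ we get
\begin{equation}
\label{eq:omega}
\omega=\sum_{i=1}^h t^i\wedge b_i,\qquad b_i=\sum_{k=i}^hp_kt^{i-k}.
\end{equation}
Since $t\chi=-\chi$, we also have
\begin{equation}
\label{eq:shift}
(xy-1)\,\omega=x\chi(y)-y\chi(x)=t\wedge\chi.
\end{equation}
It follows that $xy-1$ annihilates
\[ \rho'(x,y)=(1+y^{-1})\,\omega-\chi(x),\qquad
\delta(x,y)=(1+x^{-1})(1+y^{-1})\,\omega, \]
so both are diagonals. Also, $\delta$ is alternating and
$\delta(\zeta,\zeta^{-1})=Y(\zeta)\,\omega(\zeta,\zeta^{-1})$.

The divided power $\omega^{[s]}=\omega^{\wedge s}/s!$ is integral by
(\ref{eq:omega}); as a function it is the Pfaffian of $(\omega(x_i,x_j))$.
For $s\ge0$ the \textit{blocks} are
\[ E_{0,s}=\chi\wedge\omega^{[s]},\qquad
E_{\ell,s}=t\wedge t^2\wedge\cdots\wedge t^{\ell-1}\wedge\omega^{[s+1]}
\quad(\ell\ge1). \]
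The block $E_{\ell,s}$ has $\ell+2s+1$ variables. The second formula also
makes sense for $s=-1$: the element $E_{\ell+1,-1}$ is a unit times the
Vandermonde determinant in $\ell$ variables.

\begin{lemma}
\label{lemma:low}
Let $0\le\ell\le h$, $s\ge0$ and $|B|=\ell+2s$. Then $E_{\ell,s}(y,B)$
involves only the powers $y^{\ell-h},\ldots,y^h$, and its coefficient of
$y^{\ell-h}$ is $\pm E_{\ell+1,s-1}(B)$.
\end{lemma}

\begin{pf}
Put $b_0=\chi$, so that the lowest term of $b_i$ is $t^{i-h}$ for
$0\le i\le h$. Expand $E_{\ell,s}$ by (\ref{eq:omega}). The summands
$t^i\wedge b_i$ with $i<\ell$ contribute nothing, and so only
$t,\ldots,t^h$ and $b_\ell,\ldots,b_h$ occur. The exponent $\ell-h$ appears
only in $b_\ell$. The terms containing $b_\ell$ add up to
$\pm b_\ell\wedge t\wedge\cdots\wedge t^\ell\wedge\omega^{[s]}$.
\end{pf}

\begin{lemma}
\label{lemma:add}
Let $\ell,s\ge0$ and $|B|=\ell+2s+1$. The ideal generated by
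$E_{\ell+1,s}(y,B)$ and the products
$\rho'(x,y)E_{\ell+1,s-1}(B\smallsetminus x)$, $x\in B$, contains a
polynomial in $y$ of degree at most $\ell$ whose constant term is a unit
times $E_{\ell,s}(B)$.
\end{lemma}

\begin{pf}
Let $A=t\wedge\cdots\wedge t^\ell$, and let $A_i$ be the same product with
$t^i$ omitted. Expansion in the first variable gives
\[ E_{\ell+1,s}(y,\cdot)=\sum_{i=1}^\ell(-1)^{i-1}y^iA_i\wedge\omega^{[s+1]}
-\omega(\cdot,y)\wedge A\wedge\omega^{[s]}. \]
Multiply by $1+y^{-1}$ and add $\rho'(\cdot,y)\wedge E_{\ell+1,s-1}$. The
result belongs to the ideal and equals
\[ (1+y^{-1})\sum_{i=1}^\ell(-1)^{i-1}y^iA_i\wedge\omega^{[s+1]}
-\chi\wedge A\wedge\omega^{[s]}. \]
This is a polynomial in $y$ of degree at most $\ell$. For $\ell=0$ it is
$-E_{0,s}$. For $\ell\ge1$ its constant term is
\[ A_1\wedge\bigl(\omega^{[s+1]}+t\wedge\chi\wedge\omega^{[s]}\bigr)
=A_1\wedge(\omega+t\wedge\chi)^{[s+1]}. \]
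By (\ref{eq:shift}), this is $E_{\ell,s}(B)$ times the product of the
variables in $B$.
\end{pf}

\begin{lemma}
\label{lemma:split}
For $\ell,s\ge0$, the block $E_{\ell,s}(B)$ lies in the ideal generated by
the products $\Delta(C)\,\delta(u_1,v_1)\cdots\delta(u_s,v_s)$, where $B$
is the disjoint union of the pairs $\{u_i,v_i\}$ and a set $C$ of $\ell+1$
variables.
\end{lemma}

\begin{pf}
For a collection $\pi$ of $s$ disjoint pairs $\{u_i,v_i\}$ of variables,
let $Q_\pi$ be the quotient in the Euclidean division of $P(Y)$ by the
monic polynomial $\prod_i(Y-Y(u_i))$. Set
\begin{gather*}
\delta_\pi=\prod_i\delta(u_i,v_i),\qquad \chi_\pi(z)=Q_\pi(Y(z)),\\
\omega_\pi(z,z')=(z-z')\,Q_\pi[Y(z),Y(z')].
\end{gather*}
These are Laurent polynomials with integer coefficients. We claim that
\begin{equation}
\label{eq:pf}
(-1)^s\chi\wedge\omega^{[s]}=\sum_\pi\pm\chi_\pi(z)\,\delta_\pi,\qquad
(-1)^s\omega^{[s+1]}=\sum_\pi\pm\omega_\pi(z,z')\,\delta_\pi.
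\end{equation}
Here $z$ and $z'$ are the variables not covered by $\pi$, and the sign is
that of the permutation listing them first and $u_1,v_1,\ldots,u_s,v_s$
next. The summands do not depend on the orderings chosen, since
$Y(u_i)=Y(v_i)$ wherever $\delta_\pi\ne0$.

All four expressions are alternating, so it suffices to evaluate them on
words with distinct letters. At most one such letter is $-1$, and
$\omega(u,v)=0$ unless $uv=1$ or $-1\in\{u,v\}$. Therefore all four vanish
unless the word contains $s$ pairs $\{\zeta_i,\zeta_i^{-1}\}$. Let $\pi$
consist of such pairs, and put $Y_i=Y(\zeta_i)$ and
$\Omega=\prod_i\omega(\zeta_i,\zeta_i^{-1})$. The $Y_i$ are distinct roots
of $P$. Hence $Q_\pi=P/\prod_i(Y-Y_i)$ and
\[ \delta_\pi=Y_1\cdots Y_s\,\Omega,\qquad
Q_\pi(0)\,\delta_\pi=(-1)^sP(0)\,\Omega. \]
Consider the first identity, or the second one with $zz'\ne1$. Only the
term given by $\pi$ can be nonzero on either side. If no uncovered letter
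is $-1$, both sides vanish. If one of them is $-1$, the two sides agree by
the last formula.

There remains the second identity on a word made of $s+1$ inverse pairs,
with values $Y_0,\ldots,Y_s$. The left side has one term, and the right
side has one for each choice of the uncovered pair. Their ratio is
\[ \sum_{k=0}^s\ \prod_{i\ne k}\frac{0-Y_i}{Y_k-Y_i}=1, \]
by Lagrange interpolation of the constant $1$. This proves (\ref{eq:pf}).

The first identity is the case $\ell=0$ of the lemma. For $\ell\ge1$, take
the exterior product of the second with $t\wedge\cdots\wedge t^{\ell-1}$.
The factor multiplying $\delta_\pi$ is
$\pm(t\wedge\cdots\wedge t^{\ell-1}\wedge\omega_\pi)(C)$. It is a Laurent
polynomial alternating in $C$, hence divisible by $\Delta(C)$.
\end{pf}

\section{Algebraic cut-and-paste}
\label{sect:alg}

We return to arbitrary $m$ and attach an ideal to each region. Let the
Young diagram of $\lambda\in\cP_N$ have columns of heights
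$c_1\ge c_2\ge\cdots$; empty columns are allowed. An \textit{even tile} of
shape $\lambda$ is a product
\[ \Delta(C_1)\,\Delta(C_2)\cdots\ d_1d_2\cdots\in R_N,\qquad|C_i|=c_i, \]
where the $d_i$ are diagonals and each of the $N$ variables is assigned to
exactly one factor. For even $m$, an \textit{odd tile} of shape $\lambda$
is defined in the same way, except that $\Delta(C_1)$ is replaced by a
block $E_{c_1,s}(B)$, $s\ge0$. Thus the parity of a tile is that of
$N-|\lambda|$.

Let $I_N(\Lambda)$ be the ideal generated by the tiles with shape in
$\Lambda$. For even $N$ we have $I_N(\{\emptyset\})=I_N$.

Write $y=t_N$. For an ideal $I\subseteq R_N$ and $1\le j\le r$, let
$\partial_jI$ be the set of $g\in R_{N-1}$ for which $I$ contains an element
\[ g+g_1y+\cdots+g_{r-j}\,y^{r-j},\qquad g_i\in R_{N-1}. \]
These are ideals, and $\partial_1I\supseteq\cdots\supseteq\partial_rI$.
As $y$ is a unit, any $r-j+1$ consecutive powers of $y$ may be used in the
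definition, with $g$ the coefficient of the lowest.

Let us look again at $m=5$, $N=3$, $\Lambda=\{(1)\}$, and write
$I=I_3(\Lambda)$. The tile $\rho(t_1,y)$ shows that $1\in\partial_1I$. The
difference $\rho(t_2,y)-\rho(t_1,y)$ shows that $t_2-t_1\in\partial_2I$.
Diagonals in $t_1,t_2$ belong to $\partial_4I$. We have recovered the tiles
of shapes $(2)\in\Lambda_1$, $(1,1)\in\Lambda_2$ and
$\emptyset\in\Lambda_4$. The same happens for every region.

\begin{lemma}
\label{lemma:step}
For every down-set $\Lambda\subseteq\cP_N$, $N\ge1$, and every $j$,
\[ I_{N-1}(\Lambda_j)\subseteq\partial_jI_N(\Lambda). \]
\end{lemma}

\begin{pf}
Write $I=I_N(\Lambda)$. Let $\tau\in R_{N-1}$ be a tile of shape
$\nu\in\Lambda_j$, and let $\ell$ be the number of nonzero parts of $\nu$,
which is the height of its first column. Since the ideals $\partial_jI$
decrease, we may assume that $j$ is the largest index with
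$\nu^{(j)}\in\Lambda$. In each case below we alter one factor of $\tau$ and
keep the others.

\smallskip\noindent\textit{Case 1: $|\nu^{(j)}|=|\nu|+1$.}
Put $c=r-j$. By maximality of $j$ we have $c\le\ell$, and either $c=0$ or
$\nu_c>\nu_{c+1}$. So $\nu^{(j)}$ is obtained by lengthening a column of
height $c$.

If $\tau$ is even or $c<\ell$, this column corresponds to a factor
$\Delta(C)$, possibly with $C$ empty. Then $\tau\prod_{x\in C}(y-x)$ is a
tile of shape $\nu^{(j)}$; the block, if any, still belongs to a tallest
column. Its degree in $y$ is at most $r-j$ and its constant term is a unit
times $\tau$.

If $\tau$ is odd and $c=\ell$, apply Lemma \ref{lemma:add} to its block
$E_{\ell,s}(B)$. Multiplied by the other factors of $\tau$, the generators
in that lemma become odd tiles of shape $\nu^{(j)}$. The exception is
$s=0$, when those containing $\rho'$ become, up to units, even tiles of
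shape $\nu\le\nu^{(j)}$. All of them lie in $I$, so $\tau\in\partial_jI$.

\smallskip\noindent\textit{Case 2: $|\nu^{(j)}|=|\nu|-1$.}
Now $j\le\ell$ and, by maximality, $\nu_j>\nu_{j+1}$. So $\nu^{(j)}$ is
obtained by shortening a column of height $j$.

If $\tau$ has a factor $\Delta(C)$ with $|C|=j$, replace it by the sum in
Lemma \ref{lemma:remove}. This gives a signed sum of tiles of shape
$\nu^{(j)}$, which shows that $\tau\in\partial_jI$.

Otherwise $\tau$ is odd, $j=\ell$, and all columns but the first have
height less than $\ell$. Replacing the block $E_{\ell,s}(B)$ by
$E_{\ell-1,s+1}(y,B)$ gives a tile of shape $\nu^{(j)}$. By Lemma
\ref{lemma:low} it involves $2h-\ell+2=r-j+1$ consecutive powers of $y$,
the lowest with coefficient $\pm\tau$.

\smallskip\noindent\textit{Case 3: $\nu^{(j)}=\nu$.}
Here $m$ is even and $j=\ell+1$.

If $\tau$ is even, replace $\Delta(C_1)$ by $E_{\ell,0}(y,C_1)$. This is an
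odd tile of shape $\nu$. By Lemma \ref{lemma:low} it involves
$2h-\ell+1=r-j+1$ consecutive powers of $y$, and the lowest coefficient is
a unit times $\tau$.

If $\tau$ is odd, then by Lemma \ref{lemma:split} it suffices to treat the
products in which the block is replaced by $s$ diagonals and a factor
$\Delta(C)$ with $|C|=\ell+1=j$. Replace this $\Delta(C)$ by the sum in
Lemma \ref{lemma:remove}. We get a signed sum of even tiles of shape $\nu$,
so each such product lies in $\partial_jI$.
\end{pf}

\begin{prop}
\label{prop:family}
For every down-set $\Lambda\subseteq\cP_N$, the ideal $I_N(\Lambda)$
contains a triangular family with $|W_N(\Lambda)|$ elements.
\end{prop}

\begin{pf}
We use induction on $N$. For $N=0$ the region is empty unless
$\emptyset\in\Lambda$. In that case it has one word, and $1\in R_0=\ZZ$ is
a tile.

Let $N\ge1$. Each $\Lambda_j$ is a down-set, so $I_{N-1}(\Lambda_j)$
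contains a triangular family $F_j$ with $|W_{N-1}(\Lambda_j)|$ elements.
For $g\in F_j$, Lemma \ref{lemma:step} provides an element
\[ g\,y^{j-1}+g_1y^j+\cdots+g_{r-j}\,y^{r-1}\in I_N(\Lambda). \]
Its lowest monomial is $y^{j-1}$ times that of $g$, with coefficient $1$.
As $j$ and $g$ vary, these elements form a triangular family. By
Proposition \ref{prop:cut} it has the required size.
\end{pf}

\begin{pf}[Proof of Theorem \ref{theo:basis}]
Let $W=W_N(\{\emptyset\})$ and let $J\subseteq I_N$ be the group spanned by
the family of Proposition \ref{prop:family}. Add to this family the
monomials which are not lowest in any of its members. The result is related
to the monomial basis by a triangular matrix with unit diagonal. Hence
$R_N/J$ is free and $J$ has rank $|W|$.

A product of $N/2$ diagonals vanishes on every word which cannot be split
into inverse pairs, and in particular outside $W$. So $I_N$ has rank at
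most $|W|$. Thus $I_N/J$ is a torsion subgroup of the free group $R_N/J$,
and $I_N=J$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{theo:main}]
By Proposition \ref{prop:top}, $H^n(X;\ZZ)/L(X)$ embeds in $R_N/I_N$, which
is free by Theorem \ref{theo:basis}.
\end{pf}

\section{Hodge classes}
\label{sect:hodge}

The integral Hodge conjecture for $X$ asserts that every class of type
$(k,k)$ in $H^{2k}(X;\ZZ)$ is an integer combination of classes of
subvarieties. We use the following result of Ran \cite{R}, Shioda \cite{S}
and Aoki \cite[Theorem A]{A}: if $m$ is prime, or $m=4$, or every prime
factor of $m$ exceeds $n+2$, then the standard subspaces span
$H^n(X;\QQ)\cap H^{n/2,n/2}(X)$ over $\QQ$.

\begin{coro}
\label{coro:hodge}
Let $n\ge2$ be even. Suppose that $m$ is prime, or $m=4$, or every prime
factor of $m$ exceeds $n+2$. Then
\[ L(X)=H^n(X;\ZZ)\cap H^{n/2,n/2}(X), \]
and the integral Hodge conjecture holds for $X$.
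\end{coro}

\begin{pf}
An integral Hodge class of degree $n$ has a nonzero multiple in $L(X)$, so
it lies in $L(X)$ by Theorem \ref{theo:main}. The other degrees are covered
by the Lefschetz theorem and Poincar\'e duality. For $2k<n$, the group
$H^{2k}(X;\ZZ)$ is generated by $\eta^k$. For $2k>n$, it is generated by
the class of a linear space of dimension $n-k$, and every standard subspace
contains one.
\end{pf}

The corollary applies, for example, to Fermat cubics, quartics and quintics
of every even dimension, and to Fermat fourfolds of every degree prime to
$30$. For other degrees there can be Hodge classes outside
$L(X)\otimes\QQ$; this already happens on the sextic surface. Theorem
\ref{theo:main} holds in these degrees too, but it does not decide whether
such additional classes are algebraic when $n\ge4$.

\begin{thebibliography}{99}

\bibitem{AMV} E. Aljovin, H. Movasati and R. Villaflor,
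Integral Hodge conjecture for Fermat varieties,
J. Symbolic Comput. 95 (2019), 177--184.

\bibitem{A} N. Aoki,
On some arithmetic problems related to the Hodge cycles on the Fermat
varieties, Math. Ann. 266 (1983), 23--54.

\bibitem{AS} N. Aoki and T. Shioda,
Generators of the N\'eron--Severi group of a Fermat surface,
in Arithmetic and Geometry I, Progr. Math. 35, Birkh\"auser (1983), 1--12.

\bibitem{CM} L. Cerlienco and M. Mureddu,
From algebraic sets to monomial linear bases by means of combinatorial
algorithms, Discrete Math. 139 (1995), 73--87.

\bibitem{D} A. Degtyarev,
Lines generate the Picard group of a Fermat surface,
J. Number Theory 147 (2015), 454--477.

\bibitem{DS} A. Degtyarev and I. Shimada,
On the topology of projective subspaces in complex Fermat varieties,
J. Math. Soc. Japan 68 (2016), 975--996.

\bibitem{GP} A. M. Garsia and C. Procesi,
On certain graded $S_n$-modules and the $q$-Kostka polynomials,
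Adv. Math. 94 (1992), 82--138.

\bibitem{K} B. Kostant,
Lie group representations on polynomial rings,
Amer. J. Math. 85 (1963), 327--404.

\bibitem{MOY} S. Murai, H. Ohsugi and K. Yanagawa,
A note on the reducedness and Gr\"obner bases of Specht ideals,
Comm. Algebra 50 (2022), 5430--5434.

\bibitem{P} F. Pham,
Formules de Picard--Lefschetz g\'en\'eralis\'ees et ramification des
int\'egrales, Bull. Soc. Math. France 93 (1965), 333--367.

\bibitem{R} Z. Ran,
Cycles on Fermat hypersurfaces,
Compositio Math. 42 (1980/81), 121--142.

\bibitem{ST} N. C. Saldanha and C. Tomei,
Cut-and-paste of quadriculated disks and arithmetic properties of the
adjacency matrix, arXiv:0904.4814.

\bibitem{SSL} M. Sch\"utt, T. Shioda and R. van Luijk,
Lines on Fermat surfaces,
J. Number Theory 130 (2010), 1939--1963.

\bibitem{S} T. Shioda,
The Hodge conjecture for Fermat varieties,
Math. Ann. 245 (1979), 175--184.

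\end{thebibliography}

\end{document}
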